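# Uniqueness of the radial excited states of the Schrödinger–Newton and Choquard equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in each dimension $1\le d\le5$ and for each $n\ge0$, the Schrödinger–Newton system has exactly one radial bound state with $n$ nodes, up to sign and scaling, and that this state is radially nondegenerate. We also prove existence and uniqueness of the $n$-node radial solution of $-\Delta u+u=(|x|^{-\gamma}*u^2)u$ for all $d\ge3$ and $0<\gamma\le\min\{2,d-2\}$.

## 1. Introduction

Radial standing waves of the Schrödinger–Newton system in $\mathbb R^d$ solve
$$u''+\frac{d-1}{r}u'=-Uu,\qquad U''+\frac{d-1}{r}U'=-u^2,\qquad u'(0)=U'(0)=0, \tag{1}$$
where the frequency is absorbed into $U$. The system is invariant under $u\mapsto-u$ and under the scaling $(u,U)\mapsto\kappa^2(u,U)(\kappa r)$. An **$n$-node state** is a solution on $[0,\infty)$ such that $u$ has exactly $n$ zeros and $u(r)\to0$ as $r\to\infty$. For $d=3,4,5$, finding such states is the case $\gamma=d-2$ of the Choquard equation
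$$-\Delta u+u=(|x|^{-\gamma}*u^2)\,u,\qquad u\in H^1(\mathbb R^d). \tag{2}$$

### Previous results

*Ground states ($n=0$).* For $d=3$ and $\gamma=1$, uniqueness is due to Lieb [10], and nondegeneracy to Lenzmann [9] and Wei–Winter [18]. Choquard, Stubbe and Vuffray [2] proved uniqueness for (1) in every dimension by shooting and a Wronskian no-crossing argument. Recently Fan–Li–Zhang [4] proved uniqueness and nondegeneracy of positive solutions for general Riesz kernels and subcritical powers $p\ge2$; see also Xia–Zhang–Zhang [19].

*Excited states ($n\ge1$).* Existence is due to Lions [11] and Tod–Moroz [17] for $d=3$, and to Stubbe–Vuffray [15] for $d=1,2$; see the survey [14]. I know of no proof of their uniqueness. The question is the subject of Hingtgen's thesis [6], of which I have seen only the front matter. For the system with a harmonic trap, Ficek [5] notes that numerics suggest uniqueness but that the ground-state method does not apply. The analogous problem for the local equation $\Delta u-u+|u|^{p-1}u=0$ was solved for $d\ge3$ by Tang [16], after Cohen–Li–Schlag [3].

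### New results

Let $(u_a,U_a)$ be the maximal solution of (1) with $u(0)=a>0$ and $U(0)=1$.

**Theorem 1.** *Let $d\in\{1,2,3,4,5\}$. There are numbers $\infty=a_{-1}>a_0>a_1>\cdots>0$, with limit $a_\infty\ge0$, such that:*

*(a) $u_a$ has exactly $n$ zeros if $a_n\le a<a_{n-1}$, and infinitely many if $0<a\le a_\infty$.*

*(b) $(u_a,U_a)$ is an $n$-node state if and only if $a=a_n$. Up to sign and scaling there is no other $n$-node state.*

*(c) Every solution of the linearization of (1) at an $n$-node state that is regular at $0$ and has bounded first component is a multiple of the scaling mode $(2u+ru',\,2U+rU')$.*

The range $d\le5$ is the full range in which exponentially decaying states exist, by identity (4) below.

**Theorem 2.** *Let $d\ge3$ and $0<\gamma\le\min\{2,d-2\}$, or let $(d,\gamma)=(5,3)$. For every $n\ge0$, equation (2) has exactly one pair $\pm u$ of real radial solutions with exactly $n$ zeros in $(0,\infty)$. If $\gamma=d-2$, the linearization of (2) at $u$ has trivial kernel in $H^1_{\rm rad}$.*

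This includes the Choquard–Pekar equation in $\mathbb R^3$ and the mass-critical Hartree equation in every dimension $d\ge4$. Nothing is claimed about nonradial perturbations.

### Method

The key idea of [2] is that the Wronskian of two positive solutions is increasing, whereas for two decaying solutions it must vanish at infinity. That monotonicity argument stops at the first node. We combine the Wronskian of two infinitesimally close solutions with the Wronskian of the scaling mode. The resulting determinant satisfies a closed second-order equation, (6), which is regular at the nodes. It carries the required sign beyond the last node, where the argument of [2] can be restarted. The use of the scaling mode as a comparison function is classical for local equations [8, 16].

For other Riesz kernels there is no such ODE system. In Section 6 we instead compare two solutions at equal enclosed mass rather than at equal radius.

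## 2. Preliminaries

In Sections 2–5, $1\le d\le5$ and $u(0)\ne0$. Solutions depend smoothly on their initial values, and the zeros of $u$ are simple. Put
$$\rho=r^{d-1}u^2,\qquad m=\int_0^r\rho=-r^{d-1}U',\qquad \sigma=2u+ru',\qquad z=2U+rU',$$
$$g=-r^{d-1}z'=(4-d)m+r\rho,$$
$$\Pi=r^{d-1}(u'\sigma-u\sigma')=r^d(u'^2+Uu^2)+(d-2)r^{d-1}uu'.$$
In particular, $U$ is strictly decreasing. Differentiation gives
$$\Pi'=\rho z,\qquad g'=2r^{d-1}u\sigma, \tag{3}$$
and the Pohozaev identity
$$\Pi=2mU-\tfrac12r^{2-d}m^2+\frac{6-d}{2}\int_0^r s^{1-d}m^2\,ds. \tag{4}$$

**Lemma 3.** *Every solution is of exactly one of the following types.*

- **(O)** *$U>0$ throughout. Then $u$ has infinitely many zeros.*
- **(E)** *At some point $U<0$ and $uu'>0$. Then $|u|$ increases from that point on.*
- **(S)** *The solution is global, and for some $\delta>0$ and all large $r$,*
$$U\le-\delta^2,\qquad \delta\le -u'/u\le r,\qquad |U|+|z|=O(r).$$

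*In particular, the states are exactly the solutions of type (S), and for them $u,u',\sigma,\Pi$ decay exponentially.*

*Proof.* Where $U<0$,
$$(r^{d-1}uu')'=r^{d-1}(u'^2-Uu^2)>0. \tag{5}$$
This proves the assertion in (E).

Suppose $U(R)=-\delta^2<0$ and (E) fails. By (5), $uu'<0$ beyond $R$, so $u$ is bounded and the solution is global. The function $p=-u'/u>0$ satisfies
$$p'=p^2-\frac{d-1}{r}p+U.$$
If $p<\delta$ somewhere beyond $R$, then $p'\le p^2-\delta^2$ forces $p$ to reach zero. Hence $p\ge\delta$. Thus $m$ is bounded and $|U|+|z|=O(r)$. If $p\ge r$ at a large $r$, then $p'\ge p^2/2>1$ from there on, and $p$ blows up. This proves (S).

Suppose finally that $U>0$ throughout. Then $u'^2+Uu^2$ is nonincreasing, so the solution is global. Assume $u\neq0$ for large $r$. Sturm comparison on $[r/2,r]$ gives $U(r)\le Cr^{-2}$. Since
$$U(r)\ge U(r)-U(2r)\ge c\,r^{2-d}m(r),$$
we get $m\le Cr^{d-4}$. The functions $s\mapsto r^2u(rs)$ are therefore bounded in $L^2(1,2)$, and they solve linear equations with uniformly bounded coefficients. Hence $u=O(r^{-2})$ and $u'=O(r^{-3})$. Every term of (4) except the integral is then $O(r^{d-6})$. This is impossible, because the integral is positive and increasing. ∎

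If $U(0)\le0$, then (5) shows that the solution is of type (E) and has no zeros. So every state is, up to sign and scaling, some $(u_a,U_a)$.

**Lemma 4.** *For every state, $\Pi>0$ on $(0,\infty)$.*

*Proof.* If $f(0)=f(\infty)=0$ and $f'=\rho h$ with $h$ strictly decreasing, then $f>0$. For $d\le4$ the function $z$ is strictly decreasing, so this applies to $f=\Pi$.

For $d=5$ put $I=m/r^3$, $\lambda=-U(\infty)$ and $N=3U-I+3\lambda$. Then $N'=-ru^2$ and $N(\infty)=0$, so $N$ is positive and strictly decreasing. Since $(mN)'=\rho(N-I)$ and $z=(2N-I)/3-2\lambda$,
$$(\Pi-mN/3)'=\rho\,(N/3-2\lambda).$$
Hence $\Pi>mN/3>0$. ∎

## 3. The Wronskian beyond the nodes

Fix a state $(u,U)=(u_a,U_a)$. Let $\varphi=\partial_au_a$ and $\psi=\partial_aU_a$. Both $(\varphi,\psi)$ and $(\sigma,z)$ solve the linearized system
$$\Delta\varphi=-U\varphi-u\psi,\qquad \Delta\psi=-2u\varphi,$$
with initial values $(1,0)$ and $(2a,2)$ respectively. Put
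$$w=r^{d-1}(u\varphi'-u'\varphi),\qquad \mu=-r^{d-1}\psi',$$
so that $w'=-\rho\psi$ and $\mu'=2r^{d-1}u\varphi$. Define
$$D=-(zw+\Pi\psi),\qquad F=r^{d-1}D'.$$

**Lemma 5.** *We have $\Pi F'=2\rho(zF+gD)$. Equivalently,*
$$\left(\frac{r^{d-1}D'}{\Pi^2}\right)'=\frac{2\rho g}{\Pi^3}\,D. \tag{6}$$
*If $g\ge0$ on $(0,R]$, then $D>0$ and $D'>0$ on $(0,R]$.*

*Proof.* Since $zw'+\Pi'\psi=0$, we have $F=gw+\Pi\mu$. By (3),
$$F'=2r^{d-1}u(\sigma w+\varphi\Pi)+\rho(z\mu-g\psi).$$
The definitions give $\sigma w+\varphi\Pi=r^{d-1}u(\sigma\varphi'-\sigma'\varphi)$. Moreover,
$$2r^{d-1}(\sigma\varphi'-\sigma'\varphi)=z\mu-g\psi,$$
because both sides vanish at $0$ and have derivative $2r^{d-1}u(z\varphi-\sigma\psi)$. Thus $F'=2\rho(z\mu-g\psi)$. As $zF+gD=\Pi(z\mu-g\psi)$, the first identity follows. With $\Pi'=\rho z$ it gives (6).

For small $r>0$ we have $u\varphi>0$, hence $\mu>0$, $\psi<0$ and $w>0$. Also $g>0$ there, by (3). So $F>0$ near $0$, and $D>0$ near $0$ since $D(0)=0$. As long as $D>0$ and $g\ge0$, the quotient $F/\Pi^2$ is nondecreasing, so $D$ keeps increasing. ∎

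**Proposition 6.** *There is $c>0$ such that $D(r)\ge cr^{-2}$ for all large $r$.*

For $d\le4$ we have $g\ge0$ everywhere, so this follows from Lemma 5. The case $d=5$ is proved in Section 4.

**Proposition 7.** *As $r\to\infty$, $w$ tends to a limit $w_\infty>0$, while $\mu\to+\infty$ and $(\operatorname{sign}u)\varphi\to+\infty$. The function $\psi$ is bounded above.*

*Proof.* For $r\ge R_0$, with $R_0$ large, Lemma 3 gives $-2r\le\rho'/\rho\le0$. The function $\chi=r^{d-1}u\varphi$ satisfies
$$\chi'=(\rho'/\rho)\chi+w.$$
Let $W(r)=1+\max_{[R_0,r]}|w|$. Successive integrations give
$$|\chi|\le CrW,\qquad |\mu|\le Cr^2W,\qquad |\psi|\le Cr^3W,\qquad |w'|\le Cr^3\rho W.$$
By Gronwall's inequality $W$ is bounded. Hence $\psi=O(r^3)$, and $w$ converges exponentially fast to a limit $w_\infty$.

For large $r$ we have $0<-z=O(r)$. If $w_\infty\le0$, then $D=-zw-\Pi\psi$ is bounded above by an exponentially decaying function, contrary to Proposition 6. So $w_\infty>0$.

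Since $(\chi/\rho)'=w/\rho\to\infty$, eventually $\chi>0$, and then $\chi'\ge-2r\chi+w_\infty/2$. Comparison with $c/r$, for small $c>0$, gives $\chi\ge c/r$. Therefore $\mu=2\int_0^r\chi\to\infty$ and $(\operatorname{sign}u)\varphi=\chi/(r^{d-1}|u|)\to\infty$. Finally, $\psi'=-r^{1-d}\mu$ is eventually negative. ∎

## 4. Proposition 6 in dimension five

Here $g=r\rho-m$ changes sign. Put
$$I=\frac m{r^3}=-rU',\qquad \mathcal E=\frac12\int_0^r s^{-4}m^2\,ds.$$
Then $z=2U-I$, and (4) reads
$$\Pi=\tfrac12r^3I(4U-I)+\mathcal E. \tag{7}$$
By the proof of Lemma 4, $3U-I$ decreases strictly from $3$ to a negative limit. Let $r_2$ be its zero. On $(0,r_2]$ we have $U>0$, and we set
$$t=\frac IU\in(0,3],\qquad Y=\frac{\Pi}{r^3U^2}=2t-\frac{t^2}2+\frac{\mathcal E}{r^3U^2}. \tag{8}$$
Since $Y(0+)=0$ and $Y(r_2)>3/2$, there is a largest $r_1<r_2$ with $Y(r_1)=7/9$. Thus $Y'(r_1)\ge0$, and $Y\ge7/9$ on $[r_1,r_2]$.

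**Step 1: at $r=r_1$ we have $g>0$, $r^2U<9$ and $m\mathcal E<36$.**

All quantities in this step are evaluated at $r_1$. By (8), $2t-t^2/2<7/9$. Since $t\le3$, this forces $t<1/2$. Next,
$$0\le\frac{rY'}Y=\frac{r\rho U}{\Pi}(2-t)-(3-2t),$$
so
$$\frac{\Pi}{r\rho U}\le\frac{2-t}{3-2t}<1. \tag{9}$$
In particular $r\rho>\Pi/U=7m/(9t)>m$, that is, $g>0$.

Let $L=r^2U$. Completing the square,
$$\Pi=r^3\left[(ru'+\tfrac32u)^2+(L-\tfrac94)u^2\right]\ge r\rho U\left(1-\frac9{4L}\right).$$
Together with (9), this gives
$$L\le\Lambda(t):=\frac{9(3-2t)}{4(1-t)}<9.$$
By (8),
$$m\mathcal E=L^3H(t),\qquad H(t):=t\left(\tfrac79-2t+\tfrac12t^2\right),$$
and in particular $H(t)>0$.

The function $\Lambda$ is increasing, and $H$ is decreasing on $[1/4,1/2]$. On $[0,1/4]$ we have $H\le t(\frac79-\frac{15}8t)<0.081$. Evaluation at the endpoints gives the following bounds.

| Range of $t$ | $\Lambda^3\le$ | $H\le$ |
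|---|---|---|
| $[0,1/4]$ | 422 | 0.081 |
| $[1/4,3/10]$ | 460 | 0.078 |
| $[3/10,3/8]$ | 532 | 0.067 |
| $[3/8,1/2]$ | 729 | 0.037 |

In each row the product is less than $36$.

**Step 2: $D>0$ and $D'>0$ on $(0,r_1]$.**

For $s<r_1$ let $X=U(s)-U(r_1)=\int_s^{r_1}m\,\tau^{-4}d\tau$. Monotonicity of $m$ and the Cauchy–Schwarz inequality give
$$X\le\frac{m(r_1)}{3s^3},\qquad X^2\le\frac{2\mathcal E(r_1)}{3s^3}.$$
Multiplying and using Step 1, we get $X^3<8s^{-6}$. Hence
$$U(s)-2s^{-2}<U(r_1)<\pi^2/r_1^2.$$
The function $y=s^2u$ solves $y''+(U-2s^{-2})y=0$ with $y(0)=0$. A zero $s_0\in(0,r_1]$ would give $\int_0^{s_0}y'^2<(\pi/s_0)^2\int_0^{s_0}y^2$, contradicting Poincaré's inequality. So $u>0$ on $(0,r_1]$.

On this interval $g'=2\rho\,\sigma/u$ and $(\sigma/u)'=-\Pi/\rho<0$. Thus $g$ first increases and then possibly decreases. Since $g(0)=0<g(r_1)$, we have $g>0$ on $(0,r_1]$, and Lemma 5 applies.

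**Step 3: a barrier beyond $r_1$.**

As long as $D>0$, put $q=-rD'/D=-F/(r^3D)$. By Lemma 5,
$$rq'=-q(3-q)+\frac{2r\rho}{r^3\Pi}\left[r^3(qz+I)-r\rho\right].$$
Maximizing the right side over $r\rho\ge0$ gives
$$rq'\le-q(3-q)+\frac{r^3(qz+I)_+^2}{2\Pi}. \tag{10}$$
By Step 2, $q(r_1)<0$.

At a point of $[r_1,r_2]$ where $q=3/4$, the right side of (10) equals
$$-\frac{27}{16}+\frac{(6+t)^2}{32Y}.$$
This is negative, because $(6+t)^2<54Y$. Indeed, if $t\le3/7$, then $(6+t)^2<42\le54Y$. If $3/7\le t\le3$, then (8) gives
$$54Y-(6+t)^2>4(7t-3)(3-t)\ge0.$$
So $q$ cannot reach $3/4$ in $[r_1,r_2]$.

At a point $r\ge r_2$ where $q=2$, we have $qz+I=4U-I\le I/3$. By (7), the last term of (10) is at most $(4U-I)_+/I\le1/3$. Hence $rq'<0$ there, and $q$ cannot reach $2$.

Thus $q<2$ beyond $r_1$ for as long as $D>0$. This means that $r^2D$ is increasing. So $D$ never vanishes, and Proposition 6 follows. ∎

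## 5. Proof of Theorem 1

The next lemma is the no-crossing argument of [2, Lemma 3.1], started at a positive radius.

**Lemma 8.** *Suppose that two solutions satisfy, at $r=R$,*
$$u_2>u_1>0,\qquad \Omega:=r^{d-1}(u_1u_2'-u_1'u_2)>0,\qquad U_2<U_1,\qquad U_2'<U_1'.$$
*As long as both exist and $u_1>0$, these inequalities persist and $\Omega$ increases. In particular, if $u_1>0$ on $[R,\infty)$, the two solutions are not both states.*

*Proof.* We have
$$\Omega'=r^{d-1}(U_1-U_2)u_1u_2,\qquad \Big(\frac{u_2}{u_1}\Big)'=\frac{\Omega}{r^{d-1}u_1^2},$$
$$\big(r^{d-1}(U_1-U_2)'\big)'=r^{d-1}(u_2^2-u_1^2).$$
So none of the inequalities can be the first to fail. For two states, $\Omega\to0$ by Lemma 3. ∎

Let $Z(a)\in\{0,1,\dots,\infty\}$ be the number of zeros of $u_a$.

**Lemma 9.** *Suppose $a$ gives an $n$-node state. For small $\varepsilon\ne0$, the solution with parameter $a+\varepsilon$ is of type (E). It has $n$ zeros if $\varepsilon>0$, and $n+1$ zeros if $\varepsilon<0$.*

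*Proof.* After changing the sign of the whole family $u_a$ if necessary, we may assume $u>0$ near infinity. Since $\psi$ is bounded above and $z\le-2\delta^2$ eventually, there is $b>0$ with $\psi+bz<0$ for all large $r$. Also $\sigma,\Pi\to0$ and $g$ is bounded. By Proposition 7 we can choose $R$ beyond the last zero of $u$ so that $U(R)<0$ and, at $R$,
$$\varphi+b\sigma>0,\qquad w-b\Pi>0,\qquad -(\psi+bz)>0,\qquad \mu+bg>0. \tag{11}$$

Consider the solutions
$$(u^\varepsilon,U^\varepsilon)(r)=\kappa^2(u_{a+\varepsilon},U_{a+\varepsilon})(\kappa r),\qquad \kappa=1+b\varepsilon.$$
For small $\varepsilon$, the function $u^\varepsilon$ has $n$ zeros in $[0,R]$, and $U^\varepsilon(R)<0$. The quantities in (11) are the derivatives at $\varepsilon=0$ of
$$u^\varepsilon,\qquad r^{d-1}\big(u(u^\varepsilon)'-u'u^\varepsilon\big),\qquad -U^\varepsilon,\qquad -r^{d-1}(U^\varepsilon)'.$$

For $\varepsilon>0$, apply Lemma 8 with $u_1=u$ and $u_2=u^\varepsilon$. It shows that $u^\varepsilon$ has no further zero and is not a state. So it is of type (E).

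For $\varepsilon<0$, apply it with $u_1=u^\varepsilon$ and $u_2=u$. If $u^\varepsilon$ had no zero beyond $R$, then $0<u^\varepsilon<u$ there. It would then be global and a state, which Lemma 8 excludes. So it has a further zero. By (5) it has only one, and it is of type (E). ∎

*Proof of (a) and (b).* Since zeros are simple, $Z$ is lower semicontinuous. Type (E) is an open condition, and $Z$ is locally constant at parameters of type (E). By Lemmas 3 and 9, the set $\mathcal A=\{a:Z(a)<\infty\}$ is open, and $Z$ is nonincreasing on each of its components. The discontinuities of $Z$ in $\mathcal A$ are exactly the states. At each of them $Z$ is right-continuous and drops by one.

No component of $\mathcal A$ has a finite right endpoint. At such an endpoint $Z=\infty$, so lower semicontinuity would force $Z\to\infty$ from the left, contradicting monotonicity.

The rescaled solution $a^{-1}(u_a,U_a)(r/\sqrt a)$ has initial values $(1,1/a)$. The solution with initial values $(1,0)$ is of type (E) and has no zeros. Hence $Z(a)=0$ for large $a$, and $\mathcal A=(a_\infty,\infty)$ for some $a_\infty\ge0$.

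Finally, $Z(a)\to\infty$ as $a\downarrow a_\infty$. If $a_\infty>0$, this is lower semicontinuity. If $a_\infty=0$, it holds because $u_a/a$ converges locally in $C^1$ to the regular radial solution of $\Delta f+f=0$ with $f(0)=1$, which has infinitely many zeros.

Thus $Z$ drops from $n+1$ to $n$ at exactly one point $a_n$, and this point gives the only $n$-node state.

*Proof of (c).* The regular solutions of the linearized system are spanned by $(\varphi,\psi)$ and $(\sigma,z)$. We have $\sigma\to0$, while $|\varphi|\to\infty$ by Proposition 7. ∎

*Proof of Theorem 2 for $\gamma=d-2$.* Solutions of (2) are bounded, of class $C^2$, and tend to zero at infinity [13]. Let $c_d=(d-2)|\mathbb S^{d-1}|$. A radial solution $u$ of (2) gives the solution
$$\big(\sqrt{c_d}\,u,\ |x|^{2-d}*u^2-1\big)$$
of (1), with $U(\infty)=-1$. Conversely, every state has $-\infty<U(\infty)<0$, so exactly one of its rescalings has $U(\infty)=-1$, and that rescaling gives a solution of (2). This proves existence and uniqueness.

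A radial kernel element $f$ gives the regular solution $(\sqrt{c_d}f,\ 2|x|^{2-d}*(uf))$ of the linearized system. Both of its components tend to zero. Since $z\to-2$, part (c) gives $f=0$. ∎

## 6. Riesz kernels

Let $d\ge3$ and $0<\gamma\le\min\{2,d-2\}$. This section is independent of Sections 2–5, so it also gives a second proof of uniqueness in the Newtonian cases $d=3,4$. It combines Nehari's rescaling of nodal pieces, Picone's inequality, and monotone transport in the spirit of McCann [12].

Write
$$B(f_1,f_2)=\iint\frac{f_1(x)f_2(x')}{|x-x'|^{\gamma}}\,dx\,dx',\qquad J(f)=\|f\|_{H^1}^2-\tfrac12B(f^2,f^2).$$
The form $B$ is positive definite. Let $k(r,s)$ be the mean of $|x-x'|^{-\gamma}$ over $|x|=r$, $|x'|=s$, and put
$$K(\xi,\eta)=k(\xi^{-1/2},\eta^{-1/2}).$$
This function is homogeneous of degree $\theta=\gamma/2\le1$.

**Lemma 10.** *$K$ is concave on $(0,\infty)^2$ and nondecreasing in each variable.*

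*Proof.* If $\gamma=d-2$, Newton's theorem gives $K=\min(\xi,\eta)^\theta$.

If $\gamma<d-2$, then $k$ is $C^1$, and smooth off the diagonal. The function $G=-\Delta|x|^{-\gamma}=\gamma(d-2-\gamma)|x|^{-\gamma-2}$ is positive, locally integrable and radially decreasing. For a unit vector $e$, the divergence theorem gives
$$k_r(r,s)=-\frac{(\mathbf 1_{\{|x|<r\}}*G)(se)}{|\mathbb S^{d-1}|\,r^{d-1}}.$$
A convolution of nonnegative radially nonincreasing functions is radially nonincreasing. So $k_r\le0$ and $k_{rs}\ge0$. By symmetry, $K_\xi,K_\eta,K_{\xi\eta}\ge0$ off the diagonal.

By Euler's relation for $K_\xi$ and $K_\eta$, the Hessian form of $K$ on the vector $(\xi X_1,\eta X_2)$ equals
$$-\xi\eta K_{\xi\eta}(X_1-X_2)^2-(1-\theta)\big(\xi K_\xi X_1^2+\eta K_\eta X_2^2\big)\le0.$$
Since $K$ is $C^1$, concavity extends across the diagonal. ∎

**Lemma 11.** *Let $u,v$ be radial solutions of (2) with $n$ zeros. Let $u_0,\dots,u_n$ and $v_0,\dots,v_n$ be their restrictions to successive nodal regions, extended by zero. Put*
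$$\tilde v=\sum_i t_iv_i,\qquad t_i=\|u_i\|_2/\|v_i\|_2.$$
*Then $J(\tilde v)\ge J(u)$. Equality implies that $|\tilde v|$ is a mass-preserving dilation of $|u|$.*

*Proof.* In this proof set
$$y=|\mathbb S^{d-1}|^{1/2}r^{(d-1)/2}u,\qquad \rho=y^2,\qquad c_0=\tfrac14(d-1)(d-3).$$
Define $\tilde y,\tilde\rho$ from $\tilde v$ in the same way. Then $\|\nabla u\|_2^2=\int(y'^2+c_0y^2/r^2)\,dr$, and likewise for $\tilde v$. The equation becomes
$$y''=Qy,\qquad Q=1-V+\frac{c_0}{r^2},\qquad V(r)=\int_0^\infty K(r^{-2},s^{-2})\rho(s)\,ds.$$
Here $V=|x|^{-\gamma}*u^2$ is $C^1$ and tends to zero. So $y$ and $y'$ decay exponentially. Euler's relation gives $0\le-rV'\le\gamma V$.

*Step 1: positivity of $P=y'^2-Qy^2$.* We have $P'=-Q'\rho$ and $P(\infty)=0$. By Lemma 10, $V$ is a concave function of $r^{-2}$. Hence $r^3Q'=-r^3V'-2c_0$ is nondecreasing.

Near $0$ we have $P>0$. For $d=3$ this holds because $P(0)=y'(0)^2>0$. For $d\ge4$ it holds because $P(0+)=0$ and $Q'<0$ near $0$. Thus $P$ is nondecreasing on an initial interval, possibly empty, and then decreases strictly to zero. So $P>0$ on $(0,\infty)$.

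*Step 2: kinetic energy.* Define the increasing homeomorphism $T$ of $(0,\infty)$ by
$$\int_0^{T(r)}\tilde\rho=\int_0^r\rho=:m.$$
By the choice of the $t_i$, it maps nodes to nodes. Between nodes $T'=\rho/\tilde\rho(T)$, so $T$ is locally absolutely continuous. Also $T(r)/r$ has a positive limit at $0$. This and exponential decay justify the integrations by parts below.

Regard $\rho$ and $\tilde\rho$ as functions of the enclosed mass $m$. On each nodal interval in the variable $m$, the function $\tilde\rho$ belongs to $H^1_0$, and
$$\rho_m=\frac{2y'}y,\qquad \rho_{mm}=-\frac{2P}{\rho^2},\qquad \int\tilde y'^2\,dr=\frac14\int\tilde\rho_m^2\,dm.$$
For smooth $f$ with compact support in such an interval, Picone's identity reads
$$\int f_m^2\,dm-\int\frac{2P}{\rho^3}f^2\,dm=\int\frac{(\rho f_m-\rho_mf)^2}{\rho^2}\,dm\ge0.$$
Since $P>0$, the inequality extends to $H^1_0$ by Fatou's lemma. Taking $f=\tilde\rho$ and summing over the intervals gives
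$$\int\tilde y'^2\,dr\ge\frac12\int\frac P{T'^2}\,dr.$$

By strict convexity of $\tau\mapsto\tau^{-2}$,
$$\frac1{T'^2}\ge\frac{3r^2}{T^2}-\frac{2r^3T'}{T^3}=\left(\frac{r^3}{T^2}\right)',$$
with equality only where $T'=T/r$. Integrate by parts, using $P'=(V'+2c_0r^{-3})\rho$ and $\int\rho T^{-2}dr=\int\tilde y^2r^{-2}dr$. We obtain
$$\|\nabla\tilde v\|_2^2\ge-\frac12\int r^3V'\,T^{-2}\rho\,dr, \tag{12}$$
with equality only if $T$ is linear.

For $u$ itself, $2\int y'^2=\int P=-\int rP'$. This is the virial identity
$$\|\nabla u\|_2^2=-\frac12\int rV'\rho\,dr. \tag{13}$$

*Step 3: interaction energy.* We have
$$B(\tilde v^2,\tilde v^2)=\iint K\big(T(r)^{-2},T(s)^{-2}\big)\rho(r)\rho(s)\,dr\,ds.$$
For $r\ne s$, bound the concave function $K$ by its tangent plane at $(r^{-2},s^{-2})$. Since $\int K_\xi(r^{-2},s^{-2})\rho(s)\,ds=-\frac12r^3V'(r)$, symmetry gives
$$\tfrac12B(\tilde v^2,\tilde v^2)-\tfrac12B(u^2,u^2)\le-\frac12\int r^3V'\,(T^{-2}-r^{-2})\rho\,dr. \tag{14}$$
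As $\|\tilde v\|_2=\|u\|_2$, the relations (12)–(14) prove the lemma. ∎

**Uniqueness in Theorem 2.** Let $u,v,\tilde v$ be as in Lemma 11. Testing the equation for $v$ with $v_i$ gives $\|v_i\|_{H^1}^2=B(v^2,v_i^2)$. Therefore
$$J(\tilde v)=J(v)-\tfrac12B(\tilde v^2-v^2,\tilde v^2-v^2).$$
So $J(u)\le J(\tilde v)\le J(v)$. Exchanging $u$ and $v$ shows that equality holds throughout. Hence $\tilde v=v$, and $|v|$ is a mass-preserving dilation of $|u|$.

For solutions, $J=\frac12\|\cdot\|_{H^1}^2$. Thus $\|\nabla u\|_2=\|\nabla v\|_2$, and the dilation is trivial. Since zeros are simple, $v=\pm u$. ∎

**Existence in Theorem 2.** We optimize an eigenvalue over potentials, a classical device (compare [7, 1]). For $h\in L^2_{\rm rad}$ put $V_h=|x|^{-(d+\gamma)/2}*h$. By the Hardy–Littlewood–Sobolev inequality, $h\mapsto V_h$ is bounded into $L^{2d/\gamma}$. Define a self-adjoint operator $A_h$ on $H^1_{\rm rad}$ by
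$$\langle A_hf,f\rangle_{H^1}=\int V_hf^2.$$
By Strauss's theorem, the embedding $H^1_{\rm rad}\subset L^{4d/(2d-\gamma)}$ is compact. So $A_h$ is compact, and weak convergence of $h$ implies norm convergence of $A_h$.

Let $\nu(h)$ be the $(n+1)$-st max–min value of $A_h$. It is weakly sequentially continuous, positively homogeneous, and positive when $h>0$. It therefore attains a positive maximum $\nu$ on the unit ball, at some $h$ with $\|h\|_2=1$. A corresponding eigenfunction $f$, normalized in $H^1$, solves
$$-\Delta f+f=\nu^{-1}V_hf.$$
This eigenvalue is simple, because the Wronskian $r^{d-1}(f_1f_2'-f_1'f_2)$ of two eigenfunctions is constant and integrable, hence zero.

So $\nu(\cdot)$ is differentiable at $h$, and the Lagrange condition gives $|x|^{-(d+\gamma)/2}*f^2=\nu h$. By the composition formula for Riesz kernels, $V_h$ is a positive multiple of $|x|^{-\gamma}*f^2$. Hence a multiple $u$ of $f$ solves (2).

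Exactly $n$ eigenvalues of $A_h$ exceed $\nu$. Thus the radial operator $-\Delta+1-\nu^{-1}V_h$ has exactly $n$ negative eigenvalues. By Sturm's oscillation theorem, its zero mode $u$ has exactly $n$ zeros. This completes the proof of Theorem 2. ∎
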